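\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fj}{\mathfrak j}
\newcommand{\half}{\tfrac12}
\newcommand{\GR}{\Gamma_{\R}}
\DeclareMathOperator{\tRe}{Re}
\DeclareMathOperator{\tIm}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title[Subconvexity for $GL(d)\times GL(2)$]{Subconvexity for $GL(d)\times GL(2)$ $L$-functions in the conductor dropping range}
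\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11F70, 11M41}
\keywords{Hecke-Maass form, subconvexity, special points}

\begin{abstract}
Let $\phi$ be a Hecke-Maass cusp form for $SL(d,\Z)$, with $d\ge3$ arbitrary, and let $u_j$ be one for $SL(2,\Z)$ with eigenvalue $1/4+t_j^2$. We prove a subconvex bound for $L(u_j\times\phi,\frac12+it)$ throughout the conductor dropping range, provided that $t$ stays at distance $t_j^\epsilon$ from the special points $\pm t_j$. The bound also holds at the special points themselves when the Langlands parameters of $\phi$ have a common size between $t_j^\epsilon$ and $t_j/2$. Earlier results in this range required either $d\le2$, or $d=3$ and distance $t_j^{3/5+\epsilon}$.
\end{abstract}

\maketitle

\section{Introduction}

An $L$-function is hardest to bound where its analytic conductor is unusually small. We study this problem for $L(u_j\times\phi,\frac12+it)$. Here $\phi$ is a Hecke-Maass cusp form for $SL(d,\Z)$ with Langlands parameters $\mu_1(\phi),\dots,\mu_d(\phi)$, and $u_j$ is a Hecke-Maass cusp form for $SL(2,\Z)$ with eigenvalue $1/4+t_j^2$. For fixed $\phi$ the conductor has size $(UV)^d$, where
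\begin{equation}\label{UV}
U=1+\big||t|-t_j\big|,\qquad V=1+|t|+t_j,
\end{equation}
and the convexity bound is $(UV)^{d/4+\epsilon}$. The conductor thus drops from $t_j^{2d}$ to $t_j^d$ as we approach the special points $\frac12\pm it_j$, which arose in the deformation theory of Phillips and Sarnak \cite{PS}.

Subconvexity at these points has mostly been approached through moments. Building on the large sieve of Luo \cite{Luo}, Young \cite{Young} for $d=3$ and Chandee and Li \cite{CL} for $d=4$ proved that
$$\sum_{t_j\le T}\left|L(u_j\times\phi,\half+it_j)\right|^2\ll T^{2+\epsilon}.$$
Qi \cite{Qi} shortened the interval when $d=3$, and L. Li \cite{LLi} has recently shown for all $d\geq 3$ and $1\le\Delta\le T$ that
$$\sum_{T\le t_j\le T+\Delta}\left|L(u_j\times\phi,\half+it_j)\right|^2\ll T^\epsilon\big(T\Delta+T^{d/2}\big).$$
For a single $L$-function these estimates return the convexity bound and no more.

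Individual bounds are known in low degree. Michel and Venkatesh \cite{MV} proved subconvexity for all $t$ when $d\le2$. For $d=3$, following Munshi's work in the $t$-aspect \cite{Munshi}, Huang \cite{Huang} proved it when $U\ge V^{3/5+\epsilon}$. Nelson's theorem \cite{Nelson} covers standard $L$-functions of every degree, but it excludes conductor dropping, and $u_j\times\phi$ is not known to be automorphic for $d\ge4$. For general $\phi$ with $d\ge4$, the only published improvement on convexity that we know of is the logarithmic one of Soundararajan and Thorner \cite{ST}.

We obtain a power saving for every $d$, and we allow $U$ to be an arbitrarily small power of $V$.

\begin{thm}\label{thm:fixed}
Let $d\ge3$ and $|t|\ge t_j/2$. With $U$ and $V$ as in \eqref{UV}, we have
$$L(u_j\times\phi,\half+it)\ll_{\phi,\epsilon}(UV)^{\frac d4+\epsilon}\,U^{-\frac1{64d}}.$$
\end{thm}

Our argument is uniform in $\phi$. When $\phi$ grows, even as slowly as $t_j^\epsilon$, it gives subconvexity at the special point itself.

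\begin{thm}\label{thm:special}
Let $d\ge3$, $B\ge1$ and $1\le U\le t_j/2$. If $U/B\le|\mu_k(\phi)|\le U$ for all $k$, then
$$L(u_j\times\phi,\half+it_j)\ll_{d,B,\epsilon}(Ut_j)^{\frac d4+\epsilon}\,U^{-\frac1{64d}}.$$
\end{thm}

Both statements are the convexity bound when $U$ is bounded. Otherwise they are special cases of the following theorem, with $r=\sgn(t)t_j$.

\begin{thm}\label{thm:main}
Let $d\ge3$, $B\geq 1$, $1\le U\le V$ and $r\in\{\pm t_j\}$, and put $a_k=t+\tIm\mu_k(\phi)$. Suppose that
\begin{equation}\label{hyp}
\frac{|a_k-r|}{U},\quad\frac{|a_k+r|}{V},\quad\frac{|a_k+a_l|}{V}\ \in\ [B^{-1},B]\qquad(1\le k,l\le d).
\end{equation}
Then $L(u_j\times\phi,\frac12+it)\ll_{d,B,\epsilon}(UV)^{d/4+\epsilon}U^{-1/(64d)}$.
\end{thm}

No self-duality or temperedness is assumed. We stress that we do not beat convexity when $\phi$ is fixed and $t=t_j$ exactly. We also do not treat $|t|<t_j/2$, where the conductor does not drop.

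The main new idea is to use $\phi$ and its dual at the same time. Let $\sigma$ be the automorphic representation attached to $u_j$, and let $\pi$ be the one attached to $\phi$, twisted by $|\det|^{it}$. Since $\sigma$ is self-dual,
\begin{equation}\label{key}
|L(\half,\pi\times\sigma)|^{2d}=L(\half,\Pi_1\times\Pi_2),\qquad \Pi_1=\pi\boxplus\tilde\pi,\quad\Pi_2=\sigma\boxplus\dots\boxplus\sigma,
\end{equation}
where $\Pi_1$ and $\Pi_2$ are Eisenstein representations of $GL(2d)$. Each has $d$ archimedean parameters within $O(U)$ of $it_j$ and $d$ within $O(U)$ of $-it_j$. Because the large parameters match, the Rankin-Selberg period recovers the convexity bound in $V$ trivially. What remains is to find cancellation in a theta series that oscillates only at scale $U$.

Bounding a period through the size of one of its factors goes back to Bernstein and Reznikov \cite{BR}; see also \cite{MV,BJN}. H. He \cite{He} suggested doing this with the Eisenstein factor on $GL(n)\times GL(n)$. Our test vectors are modelled on the microlocalized vectors of Nelson and Venkatesh \cite{NV}. From Nelson \cite{Nelson} we borrow the use of Eisenstein wave packets to raise an $L$-function to a power, and of Rankin-Selberg unfolding to control their mass. The local integral is evaluated by a formula of Li, Liu, Su and Sun \cite{LLSS}.

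In \S\ref{sec:setup} to \S\ref{sec:period} we reduce Theorem \ref{thm:main} to three propositions, which are proved in \S\ref{sec:lower} to \S\ref{sec:mass}. A sketch of the argument is given in \S\ref{sec:outline}.

\section{Initial setup}\label{sec:setup}

We keep the hypotheses of Theorem \ref{thm:main} and assume, as we may, that $U$ is large. The representations $\pi$ and $\sigma$ are unramified at every prime, their conductors are $V^{O(1)}$, and $L(s,\pi\times\sigma)=L(u_j\times\phi,s+it)$ is entire. Write $\mu_k=\mu_k(\phi)+it=\theta_k+ia_k$. By unitarity and \cite{LRS}, after reordering,
\begin{equation}\label{mu}
\{\mu_k\}=\{-\bar\mu_k\},\qquad \theta_1\ge\dots\ge\theta_d,\qquad|\theta_k|\le\frac12-\frac1{d^2+1}.
\end{equation}
In particular $\sum\theta_k=0$. Let $\GR(s)=\pi^{-s/2}\Gamma(s/2)$. For some $\delta\in\{0,1\}$, determined by the parities of $\phi$ and $u_j$, the functional equation is
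\begin{equation}\label{FE}
L(s,\pi\times\sigma)=L(1-s,\tilde\pi\times\sigma)\prod_{k,\pm}\gamma(s+\mu_k\pm ir),\qquad\gamma(s)=i^\delta\frac{\GR(1-s+\delta)}{\GR(s+\delta)}.
\end{equation}
We have $\gamma(s)\gamma(1-s)=\pm1$. For real $|b|\ge1$ and $0\le\tRe z\le1$, Stirling's formula gives
\begin{equation}\label{stirling}
|\gamma(\half+\theta_k+ib)|\asymp|b|^{-\theta_k},\qquad
\frac{\gamma(\frac12+\theta_k+ib)}{\gamma(\frac12+\theta_k+ib+z)}=\Big(\frac{|b|}{2\pi}\Big)^z\Big(1+O\Big(\frac{(1+|z|)^A}{|b|}\Big)\Big).
\end{equation}

X. Li \cite{XLi} proved that $L(1+\epsilon,\pi_1\times\tilde\pi_1)\ll C(\pi_1)^\epsilon$ for every unitary cuspidal $\pi_1$ of conductor $C(\pi_1)$. Applying Cauchy-Schwarz to the Dirichlet series of the logarithm, we get
\begin{equation}\label{Li}
L(s,\pi_1\times\pi_2)\ll V^\epsilon\qquad\big(\tRe s=1+\epsilon,\ \ \pi_1,\pi_2\in\{\pi,\tilde\pi,\sigma\}\big).
\end{equation}
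By the Phragm\'en-Lindel\"of principle, all these $L$-functions satisfy the convexity bound up to a factor $V^\epsilon$.

Let $\cL(z)=L(\frac12+z,\pi\times\sigma)^d$, and let $\cL^\flat(z)$ be the same function without its Euler factor at $2$. Put
$$D(Y)=\frac1{2\pi i}\int_{(0)}\cL(z)Y^ze^{z^2}dz,\qquad Y_0=\prod_{k,\pm}\Big(\frac{|a_k\pm r|}{2\pi}\Big)^{d/2}\asymp(UV)^{d^2/2},$$
and define $D^\flat(Y)$ in the same way from $\cL^\flat$.

\begin{prop}\label{prop:main}
For $0<Y\le Y_0$ we have $|D^\flat(Y)|^2\ll V^\epsilon Y_0U^{-1/24}$.
\end{prop}

Let us deduce Theorem \ref{thm:main}. Shifting to $\tRe z=\frac12+\epsilon$ gives $D^\flat(Y)\ll V^\epsilon Y^{1/2}$ for $Y\le Y_0$. Combining this with Proposition \ref{prop:main}, with weights $\frac14$ and $\frac34$, we obtain
$$D^\flat(Y)\ll V^\epsilon Y_0^{1/2}U^{-1/64}(Y/Y_0)^{1/8}.$$
The Euler factor of $\cL$ at $2$ is $\sum_{m\ge0}c_m2^{-mz}$ with $c_m\ll(m+1)^A2^{7m/64}$, by \cite{LRS} and \cite{KS}. Since $\frac7{64}<\frac18$, the same bound holds for $D(Y)=\sum c_mD^\flat(Y/2^m)$. Hence
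$$\Sigma:=\frac1{2\pi i}\int_{(\epsilon)}\cL(z)Y_0^ze^{z^2}\frac{dz}z=\int_0^{Y_0}D(Y)\frac{dY}Y\ll V^\epsilon Y_0^{1/2}U^{-1/64}.$$
Moving the contour to $\tRe z=-\epsilon$ gives
$$\cL(0)=\Sigma+\frac1{2\pi i}\int_{(\epsilon)}\cL(-z)Y_0^{-z}e^{z^2}\frac{dz}z.$$
By \eqref{FE} and \eqref{stirling}, $\cL(-z)$ is a unimodular constant times $Y_0^{2z}\overline{\cL(\bar z)}\,(1+O((1+|z|)^A/U))$. So the last term is at most $|\Sigma|+O(V^\epsilon Y_0^{1/2}/U)$ in absolute value. Taking $d$-th roots proves the theorem.

\medskip
{\bf Remarks on notation.} Throughout, $n=2d$ and $e(x)=e^{2\pi ix}$. Implied constants may depend on $d$, $B$ and $\epsilon$. The small number $\epsilon$ and the large number $A$ may change from line to line. Haar measures are fixed so that unramified local integrals take their usual values.

\subsection{Outline of the proof of Proposition \ref{prop:main}}\label{sec:outline}
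Ignore convergence and take $Y=Y_0$. We construct unit vectors $\varphi_1\in\Pi_1$ and $\varphi_2\in\Pi_2$ such that
$$\frac{|D^\flat(Y_0)|^2}{Y_0}\approx\Big|\int\varphi_1(g)\varphi_2(g)\int_{z\asymp1}\vartheta(zg)\,dz\,dg\Big|,$$
where $g$ runs over unimodular lattices in $\R^n$. Here $\vartheta$ is the sum over the lattice of a unit bump function whose position and frequency both have size $\sqrt U$. Such a theta series is bounded away from the cusps, and this gives the convexity bound. The saving comes from the integral over $z$.

That integral need not be small for every $g$. However, we may translate $\varphi_1$ along a certain one-parameter subgroup without changing the size of the period, and on average along this subgroup the integral is small for every lattice. The resulting bound grows in the cusps, so we must also show that $\varphi_1$ has little mass there. This follows from the convexity bound for $L(s,\tilde\pi\times\tilde\pi)$, which appears in its constant term.

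\section{Rankin-Selberg bounds on average}\label{sec:RS}

Let $G=GL_n$ act on row vectors from the right. Let $N$ be the upper triangular unipotent subgroup, $P$ the stabilizer of $e_n=(0,\dots,0,1)$, $K=O(n)$, and $[G]=\R_{>0}G(\Q)\backslash G(\A)$. Whittaker functions are taken with respect to the standard character $\psi$ or its conjugate. At a prime, the spherical Whittaker function is normalized by $W(1)=1$. At infinity we put
$$\|W\|^2=\int_{N(\R)\backslash P(\R)}|W(p)|^2dp.$$
On an irreducible unitary generic representation this norm is $G(\R)$-invariant \cite{JS,Baruch}. We use the same notation on $GL_d$. Finally, $\Phi^0$ is the product of $e^{-\pi|x|^2}$ and the characteristic function of the integral vectors at all primes.

\begin{lem}\label{lem:parseval}
Let $\varphi$ be smooth on $[G]$, and let $\Omega(g)=\Phi(e_ng)\rho(|\det g|)\ge0$. Then
$$\int_{P(\Q)\backslash G(\A)}|\varphi|^2\Omega=\int_{N(\A)\backslash G(\A)}|W_\varphi|^2\Omega+\sum_{k=1}^{n-1}\int_{GL_k(\Q)N_k(\A)\backslash G(\A)}|\varphi^{(k)}|^2\Omega.$$
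Here $W_\varphi$ is the Whittaker coefficient, $N_k$ is the standard unipotent radical of type $(k,1,\dots,1)$, and $\varphi^{(k)}$ is the Whittaker coefficient on $GL_{n-k}$ of the constant term of type $(k,n-k)$.
\end{lem}

\begin{proof}
Expand in a Fourier series along the last column of $N$ and apply Parseval's identity. The trivial character gives the term $k=n-1$. The other characters form one orbit under $GL_{n-1}(\Q)$, which we unfold. Repeat with columns $n-1,\dots,2$.
\end{proof}

We call the terms in the sum over $k$ \emph{degenerate}. They can be removed by a local condition.

\begin{lem}\label{lem:two}
There is a power $q>1$ of $2$, depending only on $n$, such that every irreducible unramified generic representation of $G(\Q_2)$ has a vector $W^\flat$ with these properties.
\begin{enumerate}
\item It is fixed by the principal congruence subgroup $K(q)$.
\item Its restriction to $P(\Q_2)$ is supported on $N(\Q_2)P(\Z_2)$ and equals $1$ on $P(\Z_2)$.
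\item Its $P(\Q_2)$-translates vanish in every proper standard Jacquet module.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[\S5]{BZ}, every smooth $P(\Q_2)$-module $\mathcal V$ contains $\mathrm{ind}_N^P\psi\otimes\mathcal V_{N,\psi}$, functorially in $\mathcal V$. For an irreducible generic representation this submodule is the space of Kirillov functions with compact support modulo $N$. Moreover $\mathrm{ind}_N^P\psi$ has no coinvariants under the unipotent radical of a proper standard parabolic of $G$. So there is a vector satisfying (2) and (3). Now apply functoriality to the map from $C_c^\infty(P(\Q_2)/P(\Z_2))$ that sends $1_{P(\Z_2)}$ to the spherical vector. It shows that our vector is proportional to a fixed finite combination of translates of the spherical vector, the same for all representations. This gives (1).
\end{proof}

By the \emph{special data at $2$} we mean $W^\flat$ together with the characteristic function $\Phi_2$ of $e_n+q\Z_2^n$. The function $\Phi_2(e_ng)$ is supported on $P(\Q_2)K(q)$. So by (1) and (3), all degenerate terms vanish for an automorphic form with these data. By (2), the local Rankin-Selberg integral of $W^\flat$ and $\Phi_2$, against $\overline{W^\flat}$ or against a spherical function, is a positive constant depending only on $n$.

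\begin{lem}\label{lem:generic}
Let $\Pi$ be an isobaric sum on $GL_n$ of unramified unitary twists of $\pi,\tilde\pi,\sigma$. Let $W$ be a factorizable Whittaker function of $\Pi$ and let $\Phi\ge0$ be factorizable. Assume that the data are unramified at odd primes, and unramified or special at $2$. Then
$$\int_{N(\A)\backslash G(\A)}|W(g)|^2\Phi(e_ng)|\det g|^{1+\epsilon}dg\ll V^\epsilon\,\|W_\infty\|^{2-\epsilon}\mathcal S(W_\infty)^\epsilon\int_{\R^n}\Phi_\infty(x)|x|^{n\epsilon}dx,$$
where $\mathcal S(W_\infty)=\sum\|\mathcal DW_\infty\|$, with $\mathcal D$ running over a fixed basis of the elements of degree at most $n^2$ in the universal enveloping algebra.
\end{lem}

\begin{proof}
The primes contribute $O(L(1+\epsilon,\Pi\times\tilde\Pi))=O(V^\epsilon)$, by \eqref{Li}. In Iwasawa coordinates, it remains to bound $\int_{N\backslash P}|W_\infty(pk)|^2|\det p|^\epsilon dp$ uniformly for $k\in K$. With exponent $0$ in place of $\epsilon$, this integral is $\|W_\infty\|^2$. By H\"older's inequality it suffices to bound it by $O(\mathcal S(W_\infty)^2)$ with exponent $2$. Let $E_{l,l+1}$ be the simple root vectors and $\mathcal D_0=\prod_lE_{l,l+1}^{\,l}$. For diagonal $a\in P(\R)$ and any $k\in K$,
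$$\big|(\mathrm{Ad}(k^{-1})\mathcal D_0\cdot W_\infty)(ak)\big|=(2\pi)^{n(n-1)/2}|\det a|\,|W_\infty(ak)|.$$
This gives the required bound.
\end{proof}

\begin{lem}\label{lem:cusp}
Let $W=W_\infty\prod_pW_p$ be the Whittaker function of a cusp form in $\pi$ or $\tilde\pi$, with every $W_p$ spherical. The squared Petersson norm of this form is $O(V^\epsilon\|W_\infty\|^2)$, and for all $x>0$,
$$\int_{\substack{N(\A)\backslash GL_d(\A)\\|\det g|\ge x}}|W(g)|^2\Phi^0(e_dg)\,dg\ll V^\epsilon x^{-1}\|W_\infty\|^2.$$
\end{lem}

\begin{proof}
By convexity, the residue of $L(s,\pi\times\tilde\pi)=\sum\lambda(m)m^{-s}$ at $s=1$ is $O(V^\epsilon)$. This is the first claim. Next, $\sum_{m\le X}\lambda(m)\ll V^\epsilon X$ for all $X>0$. For $X\le V^A$ this follows from \eqref{Li}, and for larger $X$ from smoothing and a contour shift. In the integral, the finite adeles with $|\det|=1/m$ contribute $\lambda(m)$. Summing over $m\le|\det g_\infty|/x$ and then integrating over $g_\infty$ proves the second claim.
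\end{proof}

\section{Setting up the period integral}\label{sec:period}

\subsection{Test vectors}
For $\nu\in\mathbb C^m$, let $I(\nu)$ be the space of smooth functions on $GL_m(\R)$ such that
$$f(\bar bg)=\prod_k|\bar b_{kk}|^{\nu_k+k-\frac{m+1}2}f(g)\qquad(\bar b\text{ lower triangular}).$$
Let $W_f(g)=\int_Nf(ug)\bar\psi(u)du$ be the Jacquet integral, and write $\|f\|=\|W_f\|$. We have $\pi_\infty=I(\mu)$ and $\sigma_\infty=I(ir,-ir)$, each possibly twisted by $\sgn\det$. Such a twist applies to the whole of $\Pi_{1,\infty}$ or $\Pi_{2,\infty}$. It affects what follows only through $\delta$ and harmless signs, so we omit it from the notation.

Put $S=\diag(1_d,-1_d)$ and
$$\alpha=(\mu_1,\dots,\mu_d,\bar\mu_1,\dots,\bar\mu_d),\quad\alpha_k(s)=\alpha_k+S_{kk}s,\quad a_k=\tIm\alpha_k,\quad b_k=-S_{kk}r.$$
Let $v=(1,\dots,1)$, and let $w$ be the column vector with entries $w_k=a_k+b_k$. Then $|w_k|\asymp U$, and $vw=0$ because $w_{d+k}=-w_k$. We split the rank one matrix $wv$ as
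\begin{equation}\label{xi}
wv=\xi+\xi',
\end{equation}
where $\xi$ is lower triangular with diagonal $(a_k)$ and $\xi'$ is upper triangular with diagonal $(b_k)$. Thus $\xi=rS+O(U)$ and $\xi'=-rS+O(U)$.

Let $\ell_{kl}=U^{-1/2}$ if $S_{kk}=S_{ll}$, and $\ell_{kl}=V^{-1/2}$ otherwise. Fix a smooth function $\chi$ with $1_{[-1/2,1/2]}\le\chi\le1_{[-1,1]}$, and a small constant $c=c(d,B)>0$ to be chosen in \S\ref{sec:lower}. For upper unipotent $u$, lower unipotent $\bar u$ and $x\in\R^n$, set
\begin{gather*}
f(u)=e^{i\tr(\xi(u-1))}\prod_{k<l}\chi\Big(\frac{u_{kl}}{c\ell_{kl}}\Big),\qquad f'(\bar u)=e^{i\tr(\xi'(\bar u-1))}\prod_{k>l}\chi\Big(\frac{\bar u_{kl}}{c\ell_{kl}}\Big),\\
\Phi_\infty(x)=e^{-ixw}\prod_k\chi\Big(\frac{\sqrt U(x_k-1)}c\Big).
\end{gather*}
We extend $f$ to an element of $I(\alpha)$, and let $f_s\in I(\alpha(s))$ have the same restriction to $K$.

Take distinct $\nu_1,\dots,\nu_d\in i[-1,1]$ with sum zero, and put $\nu_{d+k}=\nu_k$. All estimates will be uniform in $\nu$, and we shall let $\nu\to0$. We extend $f'$ to the principal series induced from the \emph{upper} triangular group with exponents $ib_k+\nu_k$. In other words, if $J$ is the long Weyl element, then $f'(J\,\cdot)\in I(ib_n+\nu_n,\dots,ib_1+\nu_1)$. We write $W_{f'}$ for the Jacquet integral of $f'(J\,\cdot)$ with $\psi$ replaced by $\bar\psi$.

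The next lemma provides the one-parameter subgroup mentioned in the outline.

\begin{lem}\label{lem:X}
There is a real polynomial $X$ in $\xi$ whose diagonal $d\times d$ blocks are traceless and $O(1)$, whose lower left block is $O(U/V)$, and which satisfies $|vX^2w|\gg U$.
\end{lem}

\begin{proof}
Let $p_1$ and $p_2$ be the characteristic polynomials of the diagonal blocks of $\xi$. Consider the $n$ matrices
$$V^{-d}U^{-m}p_2(\xi)(\xi-r)^m,\qquad V^{-d}U^{-m}(\xi+r)^mp_1(\xi)\qquad(0\le m<d).$$
By Cayley-Hamilton, the second block column of $p_2(\xi)$ and the first block row of $p_1(\xi)$ vanish. In each case the remaining diagonal block is $O(V^d)$ and the lower left block is $O(UV^{d-1})$. Hence our $n$ matrices have diagonal blocks $O(1)$ and lower left block $O(U/V)$. By \eqref{hyp}, the determinant expressing them in terms of $1,\xi,\dots,\xi^{n-1}$ has absolute value
$$|\mathrm{Res}(p_1,p_2)|\,V^{-2d^2}U^{-d(d-1)}\asymp V^{-d^2}U^{-d(d-1)}.$$
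For any $\xi,v,w$, the determinant $\det(v\xi^{k+l}w)_{0\le k,l<n}$ is, up to sign, the resultant of the characteristic polynomials of $\xi$ and $\xi-wv$. Indeed, this is immediate for diagonal $\xi$, and the general case follows by conjugation and continuity. By \eqref{xi}, the resultant has absolute value $\prod_{k,l}|a_k+b_l|\asymp(UV)^{2d^2}$.

It follows that, in our basis, the quadratic form $X\mapsto vX^2w/U$ has bounded coefficients and determinant of size $1$. So it is uniformly definite on a subspace of dimension $d\ge3$. This subspace contains a unit vector satisfying the two trace conditions.
\end{proof}

We put $\tau_y=\exp(yX)$ for $|y|\le1$, and
$$\beta=U^{-d(d-1)/2}V^{-d^2/2},\qquad\kappa=\sum_{k<l\le d}(\theta_k-\theta_l).$$
The space $I(\alpha(s))$ is induced from $\pi_\infty|\cdot|^s\otimes\tilde\pi_\infty|\cdot|^{-s}$. Its elements are therefore functions on $K$ with values in $\pi_\infty\otimes\tilde\pi_\infty$. We write $\|\cdot\|_{\rm ind}$ for the resulting $L^2$-norm, which does not depend on $s$, and likewise with the two factors exchanged. Let $\cR(s)$ be the standard intertwining operator that exchanges them, normalized to preserve the spherical vector. The following lemma is proved in Appendix \ref{app}.

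\begin{lem}\label{lem:norms}
\textup{(a)} For $s\in i\R$ we have $\|f_s\|^2\asymp\|f\|_{\rm ind}^2\ll\beta U^{2\kappa}$ and $\|W_{f'}\|^2\ll\beta$. Moreover $\mathcal S(W_{f_s})$ and $\mathcal S(W_{f'})$ are $O(V^A(1+|s|)^A)$.

\textup{(b)} On $\tRe s\le0$, the operator $\cR(s)$ is holomorphic on each $K$-isotypic subspace and does not increase $\|\cdot\|_{\rm ind}$.
\end{lem}

\subsection{The period}
Let $Q\asymp V^{-d^2}$ and $M\gg U^{-d}$ be parameters. Write $L^\sharp(s)=L(s,\tilde\pi\times\tilde\pi)$, and let $\Lambda^\sharp=L^\sharp_\infty L^\sharp$ be its completion. By \eqref{hyp}, all $d^2$ archimedean parameters of $L^\sharp$ have size $V$. So if $L^\sharp(1-2s)$ has a pole $s_0$, then $s_0\in i\R$ and $|s_0|\asymp V$. In that case we put $h(s)=(1-s/s_0)e^{2s^2}$, and otherwise $h(s)=e^{2s^2}$.

Let $E(g,s)$ be the Eisenstein series induced from $\pi|\cdot|^s\otimes\tilde\pi|\cdot|^{-s}$ on the lower parabolic of type $(d,d)$, attached to $f_s$ and to the spherical vectors at all primes. We normalize the cusp forms on the Levi subgroup through their Whittaker functions, as in Lemma \ref{lem:cusp}. By Shahidi's formula \cite[Ch.~7]{Shahidi}, the Whittaker coefficient of $L^\sharp(1-2s)E(g,s)$ is then $W_{f_s}\prod_pW_p$, with $W_p$ spherical. Define
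$$\varphi_1(g)=\frac1{2\pi i}\int_{(0)}h(s)Q^sL^\sharp(1-2s)E(g,s)\,ds.$$
By the spectral theory of Eisenstein series \cite{MW}, this integral and all its derivatives converge in $L^2([G])$, and hence locally uniformly. So $\varphi_1$ is smooth, and its Fourier coefficients may be computed under the integral sign.

Since the $\nu_k$ with $k\le d$ are distinct, Shahidi's formula also shows that the Eisenstein series induced from $\sigma|\cdot|^{\nu_1}\otimes\dots\otimes\sigma|\cdot|^{\nu_d}$ have nonzero Whittaker coefficients. They form an irreducible representation with trivial central character. Let $\varphi_2$ be the element whose $\bar\psi$-Whittaker function is $W_{f'}$ at infinity, $W^\flat$ at $2$, and spherical elsewhere.

Let $\Phi$ be $\Phi_\infty$ at infinity, special at $2$, and unramified elsewhere. For $|\det g|=1$ put
\begin{gather*}
\rho(x)=\frac1{2\pi i}\int_{(0)}e^{2z^2}M^{-z}x^{\frac12+z}dz=\sqrt{\frac x{8\pi}}\exp\Big(-\frac{\log^2(x/M)}8\Big),\\
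\cE(g)=\int_0^\infty\rho(z^n)\sum_{x\in\Q^n}\Phi(zxg)\frac{dz}z,\qquad\cN(g)=\sum_{x\in\Q^n}\Phi^0(xg).
\end{gather*}
We regard $\cE$ and $\cN$ as functions on $[G]$. Our period is
$$\cI(y)=\int_{[G]}\varphi_1(g\tau_y)\varphi_2(g)\cE(g)\,dg.$$

\begin{prop}\label{prop:lower}
Let $0<Y\le Y_0$. There is a choice of $Q$ and $M$ such that, for all $|y|\le1$,
$$\lim_{\nu\to0}\cI(y)=Z(y)\Big(|D^\flat(Y)|^2+O\big(V^\epsilon Y_0U^{-1/2}\big)\Big),\qquad|Z(y)|\asymp U^\kappa(UV)^{-d^2}.$$
\end{prop}

\begin{prop}\label{prop:theta}
For every $g$ we have $\int_{-1}^1|\cE(g\tau_y)|\,dy\ll M^{1/2}U^{-1/12}\cN(g)$.
\end{prop}

\begin{prop}\label{prop:mass}
We have $\int_{[G]}|\varphi_1|^2\cN\ll V^\epsilon\beta U^{2\kappa}$.
\end{prop}

These imply Proposition \ref{prop:main}, as follows. Unfold the sum over $x$ and use $\rho(x)\ll V^\epsilon M^{-1/2}x^{1+\epsilon}$. There are no degenerate terms for $\varphi_2$, so Lemmas \ref{lem:parseval}, \ref{lem:generic} and \ref{lem:norms} give
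\begin{equation}\label{phi2}
\int_{[G]}|\varphi_2|^2|\cE|\ll\int_{P(\Q)\backslash G(\A)}|\varphi_2(g)|^2|\Phi(e_ng)|\rho(|\det g|)\,dg\ll V^\epsilon M^{-1/2}\beta U^{-d}.
\end{equation}
By Cauchy-Schwarz and Propositions \ref{prop:theta} and \ref{prop:mass},
$$\int_{-1}^1|\cI(y)|^2dy\le\int_{[G]}|\varphi_2|^2|\cE|\cdot\int_{[G]}|\varphi_1(g)|^2\int_{-1}^1|\cE(g\tau_{-y})|\,dy\,dg\ll V^\epsilon\beta^2U^{2\kappa-d-1/12}.$$
Note that $\beta^2U^{-d}=(UV)^{-d^2}\asymp Y_0^{-2}$. Letting $\nu\to0$ by Fatou's lemma and comparing with Proposition \ref{prop:lower}, we obtain $|D^\flat(Y)|^2\ll V^\epsilon Y_0U^{-1/24}$, as required.

\section{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

\subsection{The local integral}
Put
$$\cJ_y(s,z)=\int_{G(\R)}f_s(g\tau_y)f'(g)\Phi_\infty(vg)|\det g|^{\frac12+z}dg.$$

\begin{lem}\label{lem:J}
If $c$ is small enough, the integrand has compact support. For $\nu=0$ and $s,z\in i\R$,
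$$|\cJ_y(0,0)|\asymp(UV)^{-d^2},\qquad\cJ_y(s,z)=\cJ_y(0,0)\big(1+O((|s|+|z|)U^{-1/2})\big).$$
\end{lem}

\begin{proof}
Until $c$ is fixed below, implied constants do not depend on it. Let $\fj$ be the box of real matrices $T$ with $|T_{kl}|\le\ell_{kl}$, and write $\tau=\tau_y$. Since $U\le V$, we have $\fj\cdot\fj\subset nU^{-1/2}\fj$, and Lemma \ref{lem:X} gives $\tau^{\mp1}\fj\,\tau^{\pm1}\subset O(1)\fj$. Consequently the sets $1+O(c)\fj$ are stable under products, inverses, conjugation by $\tau^{\pm1}$, and passage to triangular factors. Moreover, on these sets the logarithm and the triangular factors differ from their linear approximations by matrices with entries $O(c^2/U)$.

Suppose that the integrand does not vanish at $g$. As $\tau$ is lower triangular, we may write $g=\bar bg_1=\mathsf au\bar u$, where $\bar b$ is lower triangular, $\mathsf a$ is diagonal, $u$ is upper unipotent, and $g_1,\bar u\in1+O(c)\fj$. Then $u$ is the unipotent factor of $g_1\bar u^{-1}=(\bar b^{-1}\mathsf a)u$, so $g\in\mathsf a(1+O(c)\fj)$. The support of $\Phi_\infty$ now forces $v\mathsf a=v+O(cU^{-1/2})$. Hence $g\in1+O(c)\fj$. Conversely, all the cutoffs equal $1$ on $1+c'\fj$ for some $c'\gg c$.

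Next we compute the phase for $g\in1+O(c)\fj$. Let $g_{11}$ be the upper left block of $g$. By the first paragraph and the bound $\xi-rS=O(U)$, the argument of $f(g)$ is
$$r(2\log\det g_{11}-\log\det g)+\tr\big((\xi-rS)\log g\big)+O(c^2).$$
Every term of the power series for $(\log g)_{11}-\log g_{11}$ contains two off-diagonal blocks, so this difference is $O(c^2/V)$. As $r\ll V$, the argument of $f(g)$ is $\tr(\xi\log g)+O(c^2)$. In the same way, the arguments of $f'(g)$ and $\Phi_\infty(vg)$ are $\tr(\xi'\log g)+O(c^2)$ and $-\tr(wv\log g)+O(c^2)$.

We have $f(g\tau)=f(\tau)f(\tau^{-1}g\tau)$ with $|f(\tau)|\asymp1$, and $\tau$ commutes with $\xi$. By \eqref{xi}, the integrand of $\cJ_y(0,0)$ therefore has constant argument up to $O(c^2)$. Fix $c$ so that this error is at most $1$. Then $|\cJ_y(0,0)|\asymp\mathrm{vol}(\fj)\asymp(UV)^{-d^2}$.

Finally, $f_s=H^sf$. Here $H(g)=|\det m_1/\det m_2|$, where $m_1,m_2$ are the diagonal blocks of $\bar b$ in the decomposition $g=\bar bk$ with $k\in K$. The diagonal blocks of $\tau$ have determinant $1$, so $H(g\tau)=H(\tau^{-1}g\tau)=1+O(U^{-1/2})$ on the support. The same estimate holds for $\det g$, and the second claim follows.
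\end{proof}

Let $Z_y(s,z)$ be the archimedean Rankin-Selberg integral
$$\int_{N(\R)\backslash G(\R)}W_{f_s}(g\tau_y)W_{f'}(g)\Phi_\infty(e_ng)|\det g|^{\frac12+z}dg.$$
The group $G(\R)$ has a unique open orbit on triples consisting of two flags and a vector, and $\cJ_y$ is the integral over this orbit. For $s\in i\R$, \cite[Theorem 1.6(a)]{LLSS} states that
\begin{equation}\label{LLSS}
Z_y(s,z)=C_0C_1^{z+s}C_2^{z-s}\,\cJ_y(s,z)\prod_{1\le k<l\le n}\gamma\big(\half+z+\alpha_k(s)+ib_l+\nu_l\big)^{-1}.
\end{equation}
The constants account for a sign and for our different base point in the orbit. We have $|C_0|\asymp1$, and $C_1,C_2>0$ depend only on $n$. The hypothesis of that theorem holds when $0<\frac12+\tRe z+\theta_k<1$ for all $k$, and so for $\tRe z=0$ by \eqref{mu}. The identity extends to all $z$ by analytic continuation, and its right side is holomorphic for $\tRe z\ge0$.

Now let $\nu=0$ and $s,z\in i\R$. The number $|a_k+b_l|$ has size $V$ for the $d^2$ pairs $k\le d<l$, and size $U$ for the other pairs $k<l$. Since $\sum\theta_k=0$, we have $\prod_{k<l}|a_k+b_l|^{\tRe\alpha_k}\asymp U^\kappa$. So \eqref{stirling} and Lemma \ref{lem:J} give
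\begin{equation}\label{Zasymp}
Z_y(s,z)=Z_y(0,0)A_1^{z+s}A_2^{z-s}\Big(1+O\Big(\frac{(1+|s|+|z|)^A}{\sqrt U}\Big)\Big),
\end{equation}
where $|Z_y(0,0)|\asymp U^\kappa(UV)^{-d^2}$, and where $A_1\asymp U^{d(d-1)/2}V^{d^2}$ and $A_2\asymp U^{d(d-1)/2}$ do not depend on $y$. We choose
$$Q=A_2/A_1\asymp V^{-d^2},\qquad M=A_1A_2/Y^2\asymp U^{-d}(Y_0/Y)^2.$$

\subsection{Unfolding}
Unfold $\cI(y)$ to an integral over $P(\Q)\backslash G(\A)$. It converges absolutely by Cauchy-Schwarz, \eqref{phi2} and Proposition \ref{prop:mass}, whose proof is independent of this section. We apply the polarized form of Lemma \ref{lem:parseval}. The degenerate terms vanish because those of $\varphi_2$ do.

In the remaining term we insert the integrals defining $\varphi_1$ and $\rho$, the latter on $\tRe z=\frac12+\epsilon$. Lemma \ref{lem:generic} allows us to interchange the integrations, and the integral over $N(\A)\backslash G(\A)$ is an Euler product. We move $z$ back to the imaginary axis using \eqref{LLSS}, and let $\nu\to0$ by dominated convergence. Up to a nonzero constant depending only on $n$, the limit of $\cI(y)$ is
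$$\int_{(0)}\int_{(0)}h(s)e^{2z^2}Q^sM^{-z}\,\cL^\flat(z+s)\,\overline{\cL^\flat(\bar z-\bar s)}\,Z_y(s,z)\,ds\,dz.$$
Insert \eqref{Zasymp} and $h(s)=e^{2s^2}(1+O(|s|/V))$. By the convexity bound, the error terms contribute $O(|Z_y(0,0)|V^\epsilon Y_0U^{-1/2})$. In the main term,
$$e^{2s^2+2z^2}Q^sM^{-z}A_1^{z+s}A_2^{z-s}=e^{(z+s)^2}Y^{z+s}\cdot e^{(z-s)^2}Y^{z-s}.$$
So the double integral factors, and is a constant multiple of $Z_y(0,0)|D^\flat(Y)|^2$. \qed

\section{Proof of Proposition \ref{prop:theta}}\label{sec:theta}

For a lattice $\Lambda\subset\R^n$, put $\cN(\Lambda)=\sum_{x\in\Lambda}e^{-\pi|x|^2}$. Any unit ball contains $O(\cN(\Lambda))$ points of $\Lambda$. Poisson summation gives $\cN(\Lambda^*)=\covol(\Lambda)\cN(\Lambda)$ for the dual lattice, and hence
\begin{equation}\label{scale}
\cN(z\Lambda)\le\max(1,z^{-n})\cN(\Lambda)\qquad(z>0).
\end{equation}
Let $R=\sqrt U$ and $\omega=w/(2\pi U)$, so that $|\omega|\asymp1$, $v\omega=0$ and $|vX^2\omega|\gg1$. Then
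$$\Psi(x):=\Phi_\infty(x/R)=\Psi_0(x-Rv)\,e(-Rx\omega)$$
for a fixed real function $\Psi_0\in C_c^\infty(\R^n)$.

\begin{lem}\label{lem:theta}
Let $\vartheta(g)=\sum_{x\in x_0+\Lambda}\Psi(xg)$, for any coset of any lattice $\Lambda$, and let $\eta_0=R^{-2/3}$. Then
$$\int_{-1}^1\Big|\frac1{\eta_0}\int_0^{\eta_0}\vartheta(e^\eta\tau_y)\,d\eta\Big|^2dy\ll R^{-1/3}\cN(\Lambda)^2.$$
\end{lem}

\begin{proof}
For $|\eta|\le\eta_0$, put $\Delta=R(e^\eta-1)\ll R^{1/3}$. We claim that
\begin{equation}\label{corr}
\int_{-1}^1\vartheta(e^\eta\tau_y)\overline{\vartheta(\tau_y)}\,dy\ll\cN(\Lambda)^2\Big(\Big(\frac{|\Delta|}R\Big)^{1/2}+\frac1{1+\Delta^2}\Big).
\end{equation}
The lemma follows on opening the square and applying \eqref{corr} to the cosets $e^{\eta'}(x_0+\Lambda)$ with $0\le\eta'\le\eta_0$.

The claim is trivial for $|\Delta|\le1$, so let $|\Delta|>1$. Write $\tau=\tau_y$, and call the two summation variables $x$ and $x+m$, with $m\in\Lambda$. We apply Poisson summation in $x$, and substitute $x\tau=(R-\Delta)v+x'$ in the Fourier integral. Since $v\omega=0$ and $\det\tau=1$, this gives
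$$\vartheta(e^\eta\tau)\overline{\vartheta(\tau)}=\frac1{\covol(\Lambda)}\sum_{m\in\Lambda}\sum_{k\in\Lambda^*}e(x_0k)\,e(\Theta(y))\,F(p_1,p_2),$$
where
\begin{gather*}
p_1=m\tau-\Delta v,\qquad p_2=\tau^{-1}k+\Delta\omega,\qquad\Theta(y)=R\,m\tau\omega-(R-\Delta)v\tau^{-1}k,\\
F(p_1,p_2)=\int_{\R^n}\Psi_0\big(e^\eta x'-(e^\eta-1)\Delta v\big)\Psi_0(x'+p_1)e(-x'p_2)\,dx'.
\end{gather*}
As $(e^\eta-1)\Delta\ll1$, the function $F$ is Schwartz uniformly in $\eta$. Differentiating twice in $y$,
\begin{align*}
\Theta''(y)&=R\,m\tau X^2\omega-(R-\Delta)vX^2\tau^{-1}k\\
&=(2R-\Delta)\Delta\,vX^2\omega+O\big(R(|p_1|+|p_2|)\big).
\end{align*}

Split $[-1,1]$ into $O(|\Delta|)$ intervals of length at most $1/|\Delta|$. On each of them $\lambda=1+|p_1|+|p_2|$ changes by a bounded factor, and the supremum and total variation of $F(p_1,p_2)$ are $O(\lambda^{-A})$ for any $A$. If $\lambda$ is at most a small constant times $|\Delta|$, then $|\Theta''|\gg R|\Delta|$. The second derivative test then bounds the integral over the interval by $O(\lambda^{-A}(R|\Delta|)^{-1/2})$. Otherwise the integral is trivially $O(\lambda^{-A}|\Delta|^{-3})$. Finally, for each interval,
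$$\sum_{m,k}\lambda^{-A}\ll\cN(\Lambda)\cN(\Lambda^*)=\covol(\Lambda)\cN(\Lambda)^2.$$
Summing over the intervals proves \eqref{corr}.
\end{proof}

We now prove Proposition \ref{prop:theta}. We may assume that $g\in G(\R)G(\widehat\Z)$ and $|\det g_\infty|=1$, so that $\cN(g)=\cN(\Z^ng_\infty)$. Then $\sum_x\Phi(zxg\tau_y)=\vartheta_z(\tau_y)$, where $\vartheta_z$ is the theta series of a coset of $qzR\,\Z^ng_\infty$.

In the definition of $\cE$, replace $z$ by $ze^\eta$ and average over $0\le\eta\le\eta_0$. With $\rho^*(x)=M^{1/2}\exp(-\frac1{16}\log^2(x/M))$, we have $\rho\ll\rho^*$ and $\rho(xe^{n\eta})=\rho(x)+O(\eta_0\rho^*(x))$. So Lemma \ref{lem:theta}, Cauchy-Schwarz and \eqref{scale} give
$$\int_{-1}^1|\cE(g\tau_y)|\,dy\ll(R^{-1/6}+\eta_0)\,\cN(g)\int_0^\infty\rho^*(z^n)\max\big(1,(zR)^{-n}\big)\frac{dz}z.$$
The last integral is $O(M^{1/2})$ because $MR^n\gg1$. \qed

\section{Proof of Proposition \ref{prop:mass}}\label{sec:mass}

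By Minkowski's theorem, the nonzero vectors contribute a positive proportion of $\cN(g)$. Their contribution only increases when the lattice is shrunk. Hence
$$\int_{[G]}|\varphi_1|^2\cN\ll\int_{P(\Q)\backslash G(\A)}|\varphi_1(g)|^2\Phi^0(e_ng)1_{[1/2,1]}(|\det g|)\,dg.$$
We apply Lemma \ref{lem:parseval}. By Minkowski's inequality in $s$ and Lemmas \ref{lem:generic} and \ref{lem:norms}, the Whittaker term is $O(V^\epsilon\beta U^{2\kappa})$. Since $\pi$ is cuspidal, the only nonzero degenerate term is the one with $k=d$.

After conjugating by the Weyl element that exchanges the blocks, this term involves the constant term along the lower parabolic. Use Iwasawa coordinates with Levi component $\diag(m_1,m_2)$, and put $H=|\det m_1/\det m_2|$. By Langlands' formula \cite{MW,Shahidi}, the constant term of $E(g,s)$ is the sum of the sections attached to
$$f_s\qquad\text{and}\qquad\frac{\Lambda^\sharp(-2s)}{\Lambda^\sharp(1-2s)}\cR(s)f_s.$$
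So for each fixed $H$, the constant term of $\varphi_1$ is the sum of the sections attached to
\begin{align*}
F_+(H)&=\frac1{2\pi i}\int_{(0)}h(s)Q^sL^\sharp(1-2s)\,H^sf\,ds,\\
F_-(H)&=\frac1{2\pi i}\int_{(0)}h(s)Q^s\frac{\Lambda^\sharp(-2s)}{L_\infty^\sharp(1-2s)}\,H^{-s}\cR(s)f\,ds.
\end{align*}
These are functions on $K$ with values in $\pi\otimes\tilde\pi$ and $\tilde\pi\otimes\pi$, respectively.

The modular character in these sections cancels the one in the Iwasawa measure. For fixed $H$ and a fixed element of $K$, what remains is a Petersson integral in $m_2$, and a Whittaker integral in $m_1$ against $\Phi^0(e_dm_1)$ over $|\det m_1|\asymp H^{1/2}$. The two bounds of Lemma \ref{lem:cusp} are inequalities between positive Hermitian forms, so they pass to the tensor product. The degenerate term is therefore
\begin{equation}\label{deg}
\ll V^\epsilon\int_0^\infty\big(\|F_+(H)\|_{\rm ind}^2+\|F_-(H)\|_{\rm ind}^2\big)H^{-1/2}\frac{dH}H.
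\end{equation}

We move the contour to $\tRe s=\frac14$ in $F_+$ and to $\tRe s=-\frac14$ in $F_-$. No pole is crossed, by the choice of $h$ and Lemma \ref{lem:norms}(b). By Plancherel's theorem, the integral in \eqref{deg} is then a constant multiple of the sum of the squared $L^2$-norms of the integrands, taken at $H=1$, on the new lines. The factor $e^{2s^2}$ makes the range $|s|>\sqrt V$ negligible. For $|s|\le\sqrt V$, convexity and Stirling's formula give
$$L^\sharp(1-2s)\ll V^{\frac{d^2}4+\epsilon}\quad(\tRe s=\tfrac14),\qquad\frac{\Lambda^\sharp(-2s)}{L^\sharp_\infty(1-2s)}\ll V^{-\frac{d^2}4+\epsilon}\quad(\tRe s=-\tfrac14).$$
In both cases the power $V^{\pm d^2/4}$ is cancelled by $|Q^s|$, since $Q\asymp V^{-d^2}$. By Lemma \ref{lem:norms}, the quantity \eqref{deg} is $\ll V^\epsilon\|f\|_{\rm ind}^2\ll V^\epsilon\beta U^{2\kappa}$. \qed

\appendix
\section{Proof of Lemma \ref{lem:norms}}\label{app}

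We use two standard facts. First, suppose that $I(\nu)$ is irreducible and unitary on $GL_m(\R)$, and let $f^0$ be its spherical vector with $f^0(1)=1$. Stade's formula \cite{Stade} at $s=1$ gives
\begin{equation}\label{stade}
\|f^0\|^2=c_m\prod_{k<l}\left|\frac{\GR(1+\nu_k-\nu_l)}{\GR(1-\nu_k+\nu_l)}\right|,
\end{equation}
with $c_m>0$ depending only on $m$.

Second, consider the intertwining operator on $I(\nu)$ attached to a permutation, normalized to preserve $f^0$. It is a product of rank one operators, one for each inversion $k<l$, with parameter $z=\nu_l-\nu_k$ (see \cite[Ch.~VII]{Knapp}). On functions on $K$, each factor is a left convolution along a copy of $SO(2)$. It acts on the weight $2j$ by
\begin{equation}\label{rankone}
\pm\prod_{1\le m\le|j|}\frac{2m-1-z}{2m-1+z}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:norms}]
Let $s\in i\R$. Then $I(\alpha(s))$ is irreducible, and both $\|\cdot\|$ and $\|\cdot\|_{\rm ind}$ are invariant. In \eqref{stade}, the pairs $k\le d<l$ contribute $1$ in total, by the symmetry in \eqref{mu}. Evaluating on $f^0$, we see that the two norms agree up to a constant depending only on $d$. For $f'$ all exponents are imaginary, so \eqref{stade} gives $\|W_{f'}\|^2\asymp\int_K|f'|^2\ll\beta$.

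To bound $\|f_s\|$, take a permutation in $S_d\times S_d$ that carries $\alpha(s)$ to $-\overline{\alpha(s)}$, and let $\cR_0$ be its normalized operator. By the uniqueness of invariant forms, for every $F\in I(\alpha(s))$,
$$\|F\|^2=\|f^0\|^2\int_K(\cR_0F)\overline F.$$
For $k<l$ in the same block, put $z=\alpha_l-\alpha_k$ and $x=-\tRe z$. Then $|z|\ll U$ and $0\le x\le1-2/(d^2+1)$. This pair contributes $O((1+|z|)^x)$ to \eqref{stade}, while \eqref{rankone} is
$$\ll\Big(\frac{1+|z|+|j|}{1+|z|}\Big)^x.$$
Let $\mathcal C$ be the nonnegative Casimir operator of $SO(d)\times SO(d)$, acting on $K$ from the left. It commutes with each factor of $\cR_0$, and $j\ll\lambda$ on its eigenspace with eigenvalue $\lambda^2$. The numbers $x$ add up to $2\kappa$. Therefore
\begin{equation}\label{sob}
\|F\|^2\ll\int_K\big|(U^2+\mathcal C)^{\kappa/2}F\big|^2.
\end{equation}

Left multiplication by $SO(d)\times SO(d)$ does not change $\det g$, $\det g_{11}$ or $g_{11}^{-1}g_{12}$. On its support in $K$, the function $f$ is $|(\det g_{11})^2/\det g|^{ir}$ times a function of
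$$g_{11},\qquad g_{22}-g_{21}g_{11}^{-1}g_{12},\qquad\sqrt V\,g_{11}^{-1}g_{12},$$
whose derivatives of order $m$ in the first two arguments are $O(U^m)$. So $\mathcal C^mf\ll U^{2m}$, and the support has measure $O(\beta)$. Now \eqref{sob} and H\"older's inequality give $\|f_s\|^2\ll\beta U^{2\kappa}$. The polynomial bounds for $\mathcal S$ follow from \eqref{sob}, its analogue for $f'$, and trivial bounds for derivatives. This proves (a).

For (b), the factors of $\cR(s)$ have parameters $z=\alpha_l-\alpha_k-2s$ with $k\le d<l$. By \eqref{mu}, $\tRe z>-1$ whenever $\tRe s\le0$. So by \eqref{rankone}, on each $K$-isotypic subspace $\cR(s)$ is a rational matrix function that is holomorphic and bounded in this half-plane. For $s\in i\R$ it intertwines irreducible unitary representations and preserves the induced norm of $f^0$, so it is an isometry for $\|\cdot\|_{\rm ind}$. The maximum principle completes the proof.
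\end{proof}

\end{document}
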